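# Mixed wave–Klein–Gordon couplings in two dimensions: a sharp stability criterion, anomalous decay, and blow-up

Claude

*Autonomous unpublished manuscript*

**Abstract.** In three space dimensions, every semilinear quadratic coupling of wave × Klein–Gordon type admits small global solutions. We classify these couplings in two dimensions. The zero solution is stable if and only if, in the Klein–Gordon equation, the term $u\,\partial v$ is absent and the term $\partial u\,\partial v$ is a null form. No condition on the wave equation is needed. In the stable case the wave has the tail $t^{-1+\mu}$, where $\mu$ depends on the data and can have either sign. For the coupling $u\,\partial_tv$, arbitrarily small data can blow up in finite time.

## 1. Introduction

On $\mathbb R^{1+2}$, with metric $\mathsf g=\mathrm{diag}(-1,1,1)$, put $P=\partial_t^2-\Delta$. We study real solutions of

$$
\begin{aligned}
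Pu&=F:=u\,\ell(\partial)v+\partial_\alpha u\,\ell^\alpha(\partial)v,\\
(P+1)v&=G:=(cu+c^\alpha\partial_\alpha u)v+(A^\beta u+B^{\alpha\beta}\partial_\alpha u)\partial_\beta v+G_0(v,\partial v).
\end{aligned}\tag{1.1}
$$

All coefficients are real constants, $\ell$ and $\ell^\alpha$ are polynomials of degree at most one, and $G_0$ is a quadratic form. Thus (1.1) contains every semilinear quadratic wave × Klein–Gordon interaction in both equations. The data $(u_0,u_1,v_0,v_1)$ are prescribed at $t=2$, and are smooth and supported in the unit disc.

### Previous results

LeFloch and Ma [LM] raised the question whether the terms $uv$ and $u\,\partial v$ lead to global existence or to blow-up. In three dimensions, after partial results of Dong and Wyatt [DW1], Dong [D1] proved small-data global existence for (1.1) with $G_0=0$ and all other coefficients arbitrary.

In two dimensions, the strongest results I know of for (1.1) are these.

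* Ma [M] proved global existence when $\ell=0$, $c=0$, $A=0$, and the $\partial u\,\partial v$ terms are null forms in *both* equations. This excludes $uv$ and $u\,\partial v$. His theorem also allows certain quasilinear and wave–wave terms.
* Dong [D2] and Dong, Ma and Yuan [DMY] treated null forms in both equations without compact support.

Other two-dimensional results concern quasilinear null forms [St, IS] or wave equations driven by Klein–Gordon self-interactions [DM, DW2, Ch]. Dong and Wyatt [DW2] describe general classification results in two dimensions as "not yet within reach".

### New results

Solutions are supported in $\mathcal K=\{t\ge2,\ r\le t-1\}$, where $r=|x|$. Put

$$
s=\sqrt{t^2-r^2},\qquad \gamma=t/s,\qquad q=s^2/t\approx t-r,
$$

$$
\mathcal E(t)=\|\partial u(t)\|_{H^1}+\|\partial v(t)\|_{H^1}+\|v(t)\|_{L^2}.
$$

The stability condition is

$$
A=0\quad\text{and}\quad B^{\alpha\beta}\xi_\alpha\xi_\beta=0\ \text{ for all null }\xi. \tag{N}
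$$

**Theorem 1 (classification).**

**(a)** Assume (N). Let $N$ be a sufficiently large integer and $\delta=1/N$. If the $H^{N+5}$ norm $\epsilon$ of the data is sufficiently small, the solution is global, $\sup_t\mathcal E(t)\lesssim\epsilon$, and on $\mathcal K$

$$
|u|+q|\partial u|\lesssim\epsilon\, t^{-1/2}q^{-1/2+\delta},\qquad |v|+|\partial v|\lesssim\epsilon\, t^{-1}.
$$

**(b)** Assume (N) fails. For every $k\ge1$ and $\epsilon>0$ there is $\nu>0$ with the following property. For every sufficiently large $T$, there are data of $H^k$ norm at most $\epsilon$ whose solution exists on $[2,T]$ and satisfies $\mathcal E(T)\ge e^{\nu\sqrt T}$.

Let $\mathbb H=\{s=1\}$ be the hyperbolic plane, with area element $dA$. Write $n=(t,x)/s\in\mathbb H$ and $p_\alpha=\partial_\alpha s=-n_\alpha$, and define

$$
\omega(n)=-\tfrac12|\ell(ip)|^2-\tfrac12\operatorname{Im}\big(p_\alpha\ell^\alpha(ip)\overline{\ell(ip)}\big)+\tfrac12\ell(0)\big(G_0(1,0)+G_0(0,p)\big). \tag{1.2}
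$$

**Theorem 2 (anomalous decay).** In the setting of Theorem 1(a), there are real numbers $a_\infty,\mu$ and real functions $\rho_\infty,\Psi,\theta$ on $\mathbb H$ such that, uniformly on $\mathcal K$,

$$
u=s^{-1}\big(a_\infty q^{\mu}\Psi(n)+O(\epsilon q^{-1/4})\big),
$$

$$
v=\frac{\sqrt{\rho_\infty(n)}}{s}\cos\Big(s-\frac{c\,a_\infty}2\Psi(n)\frac{q^\mu-1}{\mu}+\theta(n)\Big)+O(\epsilon t^{-1}s^{-1/4}).
$$

The quotient means $\log q$ if $\mu=0$. Moreover $\Psi=1+O(\epsilon^2)$, $0\le\rho_\infty\lesssim\epsilon^2\gamma^{-20}$, and

$$
a_\infty=\frac1{2\pi}\int u_1\,dx+O(\epsilon^2),\qquad \mu=\frac1{2\pi}\int_{\mathbb H}\omega\rho_\infty\,dA+O(\epsilon^4),
$$

$$
\int_{\mathbb H}\gamma\rho_\infty\,dA=\int(v_1^2+|\nabla v_0|^2+v_0^2)\,dx+O(\epsilon^{5/2}). \tag{1.3}
$$

For example, the system $Pu=uv+k\,\partial^\alpha u\,\partial_\alpha v$, $(P+1)v=uv$ has $\omega=(k-1)/2$. Take small multiples of fixed data with $\int u_1\ne0$ and $(v_0,v_1)\ne0$. For $k\neq1$ we get

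$$
|u(t,0)|\approx\epsilon\, t^{-1+\mu}\quad(t\to\infty),\qquad \mu\approx(k-1)\epsilon^2 .
$$

So the wave decays faster than a free wave if $k<1$, and more slowly if $k>1$. In particular, Theorem 1(a) is false with $\delta=0$.

**Theorem 3 (blow-up).** For the system $Pu=u\,\partial_tv$, $(P+1)v=u\,\partial_tv$ and every $k$, there are data of arbitrarily small $H^k$ norm whose smooth solution has finite lifespan.

Theorem 1(b) cannot be strengthened to blow-up for every system violating (N), because the case $F=G_0=0$ reduces to linear equations. We do not treat quasilinear terms or noncompact data, and we do not optimize $N$.

### Ideas

The coefficient of $\partial v$ in $G$ acts along light rays as a friction of either sign. Its size is $t^{-1}$ in three dimensions and $t^{-1/2}$ in two. Condition (N) says exactly that its leading part vanishes.

Under (N), normal forms reduce the wave equation to $PU\approx s^{-2}\omega\rho_\infty U$. This potential is scale invariant and changes the decay exponent. The resulting bound $|u|\lesssim s^{-1+\delta}$ is too weak for a direct energy estimate. We compensate by treating $cuv$ as part of the mass, and by exploiting the oscillation of $v$ in the top-order energy identity.

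We use hyperboloids and ODEs along rays as in [K, LM], and normal forms as in [Sh]. The substitution $u\mapsto u+uv$ and the variable mass appear in [DW1, D1], where the former is credited to Tsutsumi. We also use conformal inversion (compare [C]), Alinhac's ghost weight [A], a passage from linear to nonlinear instability in the spirit of [Gr], and integration over characteristic strips in the spirit of [J].

## 2. Preliminaries

For $S\ge3$ let $\Omega_S=\{t\ge2,\ t^2-r^2\le S^2\}$. The functions estimated in Sections 2–6 are smooth on $\Omega_S$ and supported in $\mathcal K$. On $\mathcal K$ we have $\gamma,q\ge1$, $s=\gamma q$, $t=\gamma^2q$ and $dx\,dt=s^2ds\,dA$. Put

$$
\|f\|=\|f\|_{L^2(\Omega_S)},\qquad \|f\|_S^2=\int_{s=S}f^2S^3\,dA .
$$

Let $L_{\alpha\beta}=x_\alpha\partial_\beta-x_\beta\partial_\alpha$ and $L_a=x^a\partial_t+t\partial_a$. Let $Z$ range over $\partial_\alpha,L_1,L_2,L_{12}$; these fields commute with $P$. Define

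$$
|f|_k=\sum_{|I|\le k}|Z^If|,\qquad |Df|=\gamma^{-1}|\partial f|+t^{-1}|Zf|,\qquad |Df|_k=\sum_{|I|\le k}|DZ^If|.
$$

Then $|Df|_k\approx\gamma^{-1}|\partial f|_k+t^{-1}|Zf|_k\lesssim|\partial f|_k$. On $\mathcal K$ we also have $|s^a|_k\lesssim s^a$ and $|n|_k\lesssim\gamma$.

Let $\partial_s=n^\alpha\partial_\alpha$ be the derivative along rays. It commutes with $L_{\alpha\beta}$, and

$$
\partial_\alpha=p_\alpha\partial_s+\frac{n^\beta}sL_{\alpha\beta},\qquad
\partial_s=\frac1\gamma\partial_t+\frac{x^a}{st}L_a,\qquad
P=\partial_s^2+\frac2s\partial_s-\frac{\Delta_{\mathbb H}}{s^2}, \tag{2.1}
$$

where $\Delta_{\mathbb H}=L_1^2+L_2^2-L_{12}^2$.

Substituting $\partial_a=t^{-1}L_a-(x^a/t)\partial_t$ gives $Pf=\gamma^{-2}\partial_t^2f+O(t^{-1}|\partial f|_1)$. The same substitution then gives, for any null form $Q$,

$$
|Pf|\lesssim\gamma^{-2}|f|_2,\qquad |\partial^2f|\lesssim\gamma^2|Pf|+q^{-1}|\partial f|_1,\qquad |Q(f,g)|\lesssim\gamma|Df||Dg|. \tag{2.2}
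$$

Recall also that $ZQ(f,g)-Q(Zf,g)-Q(f,Zg)$ is again a null form in $(f,g)$.

A *weight* is a function $Cs^a\gamma^{a'}$ with $C>0$.

**Lemma 4 (interpolation and products).** Let $w$ and $w_i$ be weights and $k\ge1$.

(i) Let $0\le j\le k$, $\vartheta=j/k$, $\mathsf p_0,\mathsf p_1\in[2,\infty]$, and $1/\mathsf p=(1-\vartheta)/\mathsf p_0+\vartheta/\mathsf p_1$. Then

$$
\big\|w_0^{1-\vartheta}w_1^\vartheta|f|_j\big\|_{L^{\mathsf p}}\lesssim\|w_0f\|_{L^{\mathsf p_0}}^{1-\vartheta}\big\|w_1|f|_k\big\|_{L^{\mathsf p_1}}^\vartheta .
$$

(ii) If $|f_i|\le w_i$ and $\sum k_i\le k$, then

$$
\Big\|w\prod_i|f_i|_{k_i}\Big\|\lesssim\sum_i\Big\|w|f_i|_k\prod_{j\ne i}w_j\Big\|.
$$

The constants do not depend on $S$ or on the constant factors in the weights.

*Proof.* (i) The flow of each $Z$ preserves Lebesgue measure. Every component in $\Omega_S$ of a nontrivial orbit meeting $\mathcal K$ has parameter length at least 1. Cut these components into segments of length between 1 and 2. At any two points of $\mathcal K$ on one segment, the values of $s$ are comparable and so are those of $t$. Hence the values of each weight are comparable.

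Apply the one-dimensional Gagliardo–Nirenberg inequality on each segment, and sum using Hölder's inequality. If $A_j$ is the left side in (i), this gives $A_j^2\lesssim A_{j-1}A_{j+1}$ for $0<j<k$, which implies (i).

(ii) We may assume $\sum k_i=k$. Put $W=w\prod w_j$. Apply (i) to $f_i$ with endpoint weights $w_i^{-1}$ and $Ww_i^{-1}$ and exponents $\infty$ and $2$. Then use the Hölder and Young inequalities. ∎

**Lemma 5 (energy).** Let $w=s^{-a}\gamma^{-a'}$ with $a'\ge0$ and $a\ge a'+3$. Suppose $M\ge0$ and $|sM_s|\le M$. Put $E^2=f_s^2+s^{-2}|\nabla_{\mathbb H}f|^2+Mf^2$. Then $|Df|\lesssim E$ and

$$
\|wE\|^2+\|wE\|_S^2\lesssim\int_{t=2}E^2dx+\Big|\int_{\Omega_S}sw^2f_s\,(P+M)f\Big|.
$$

In particular, $\|wDf\|+\|wDf\|_S\lesssim\|\partial f(2)\|_{L^2}+\|ws\,Pf\|$.

*Proof.* In an orthonormal frame containing $n$, the components of $\partial_\alpha$ are $O(\gamma)$ and those of $L_{\alpha\beta}$ are $O(t)$. Thus $|Df|\lesssim E$. By (2.1),

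$$
f_s(P+M)f=\tfrac12\partial_sE^2+\frac2sf_s^2+\frac{|\nabla_{\mathbb H}f|^2}{s^3}-\tfrac12M_sf^2-\frac{\operatorname{div}_{\mathbb H}(f_s\nabla_{\mathbb H}f)}{s^2}.
$$

Integrate against $s^3w^2\,ds\,dA$. Since $|\nabla_{\mathbb H}\gamma|\le\gamma$, the bulk term is at least $(a-a'-2)\|wE\|^2$. ∎

Next use the coordinates $\tau=\log q$ and $y=x/t\in\mathbb B$, where $\mathbb B$ is the open unit disc. For bounded functions on $\mathbb B$, define

$$
K_\sigma g(y)=\frac1{2\pi}\int\frac{g(y')\,dy'}{\sqrt{(1-e^{-\sigma})^2-|y'-e^{-\sigma}y|^2}},\qquad 
\Pi g=\frac1{2\pi}\int\frac{g(y')\,dy'}{\sqrt{1-|y'|^2}},
$$

integrating where the radicands are positive.

**Lemma 6 (representation).** If $W$ vanishes near $t=2$, extend it by zero to $t<2$ and put $\varphi=sW$ and $g=st^2PW$. Then

$$
\varphi(\tau)=(K*g)(\tau):=\int_0^\tau K_\sigma\, g(\tau-\sigma)\,d\sigma .
$$

At a point of $\Omega_S$, this formula uses only values of $g$ in $\{s\le S\}$. As operators in the supremum norm, $\|K_\sigma\|\le1$ and $\|K_\sigma-\Pi\|\lesssim e^{-\sigma/2}$.

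*Proof.* Set $(t',x')=(-t,x)/s^2=e^{-\tau}(-1,y)$. This replaces $s$ by $1/s$, and (2.1) gives $P'\varphi=s^5PW=e^{2\tau}g$. Also $\varphi=0$ for $t'<-1$. Poisson's formula in the primed variables is the stated identity. Its domain of integration contains only points with smaller $s$.

The kernel of $K_\sigma$ is positive with mass $1-e^{-\sigma}$. Let $h=e^{-\sigma}$. On $\{1-|y'|\le10h\}$ both kernels have mass $O(h^{1/2})$. Elsewhere they differ by $O(h(1-|y'|)^{-3/2})$, whose integral is $O(h^{1/2})$. ∎

## 3. The bootstrap

Assume (N) throughout Sections 3–6. Fix $w=s^{-20}$ and $\tilde w=\gamma^{-3}w$. Let $\mathsf L$ be the least constant such that, on $\Omega_S\cap\mathcal K$,

$$
|u|_2+q|\partial u|\le\mathsf L\,s^{-1}q^\delta,\qquad |v|+|\partial v|+|\partial^2v|\le\mathsf L\,s^{-1}\gamma^{-20}. \tag{3.1}
$$

Define

$$
\mathsf H=\big\|w(|v|_N+|Dv|_N)\big\|+\big\|\tilde ws|Du|_{N-1}\big\|+\big\|\tilde ws^{-1/2}|Du|_N\big\|,
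$$

$$
\eta=\mathsf L+\mathsf H+\epsilon,\qquad \zeta=\eta^{1-\delta}(\mathsf H+\epsilon)^\delta .
$$

Note that $\mathsf H+\epsilon\le\zeta\le\eta$. Implicit constants may depend on $N$, but never on $S$.

**Proposition 7.** If $N$ is large and $\eta$ is sufficiently small, then $\mathsf H\lesssim\epsilon+\eta^{3/2}$ and $\mathsf L\lesssim\zeta$.

*Proof of Theorem 1(a), assuming Proposition 7.* The second bound gives $\eta\lesssim\zeta$, and hence $\eta\lesssim\mathsf H+\epsilon\lesssim\epsilon+\eta^{3/2}$. Local theory gives $\eta\lesssim\epsilon$ at $S=3$. A solution of (1.1) continues as long as it and its first derivatives remain bounded. By continuity in $S$, the solution is global and $\eta\lesssim\epsilon$ for all $S$.

The pointwise bounds follow from (3.1). By (2.2) we also have $|\partial^2u|\lesssim\epsilon s^{-1}q^{\delta-1}$. Integrating the squares of these bounds gives $\mathcal E(t)\lesssim\epsilon$. ∎

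### Estimates at intermediate order

The weights in $\mathsf H$ do not depend on $N$. Any fixed number of derivatives therefore costs only a small power of $s$. We record this in the following notation.

For an expression $f$ in the solution, write $f\in\mathcal S_a$ if, for every $k$ and $\kappa>0$,

$$
|f|_k\lesssim\zeta s^{-a+\kappa}\gamma^{-k}\quad\text{whenever }N\text{ is large enough in terms of }k,\kappa .
$$

Write $f\in\mathcal S_a'$ if this holds with $\zeta^2$ in place of $\zeta$. Write $f\in\mathcal O_a$ if it holds with some fixed power of $\gamma$ in place of $\gamma^{-k}$. Only finitely many of these estimates are used, so one sufficiently large $N$ serves for all.

Each class is preserved by $Z$, by $\partial_s$, and by multiplication by polynomials in $n$. Multiplication by $s^{-1}$ raises the index by one. Also $\mathcal S_a'\subset\mathcal S_a\subset\mathcal O_a$ and $\mathcal O_a\mathcal S_{a'}\subset\mathcal S'_{a+a'}$.

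**Lemma 8.** We have $u\in\mathcal O_1$, $\partial u\in\mathcal O_2$ and $v\in\mathcal S_1$.

*Proof.* The domains $\Omega_S$ satisfy a uniform cone condition. Sobolev's inequality at unit scale gives $|v|_{N-2}+|Zu|_{N-3}\lesssim\mathsf Hs^{24}$. Integrating $\partial_tu$ gives $|u|\lesssim(\mathsf H+\epsilon)s^{26}$.

Interpolate these bounds with (3.1), using Lemma 4(i) in $L^\infty$. For fixed $k\ge1$, the interpolation parameter $k/(N-3)$ is at least $\delta$ and tends to zero as $N\to\infty$. Hence, for large $N$,

$$
|u|_k+|v|_k\lesssim\zeta s^{-1+\kappa},\qquad |\partial u|_k\lesssim\zeta\gamma s^{-2+\kappa}.
$$

Every term of $G$ contains $v$ or $\partial v$. So $v=G-Pv$ and (2.2) give

$$
|v|_k\lesssim(s^{-1/2}+\gamma^{-2})|v|_{k+2}\lesssim\gamma^{-1/2}|v|_{k+2}.
$$

Iterating $2k$ times proves $v\in\mathcal S_1$. ∎

Put $b=\ell(\partial)v$ and $b^\alpha=\ell^\alpha(\partial)v$. Lemma 8 gives

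$$
F=ub+\mathcal S_3,\qquad G=cuv+G_0+\mathcal S_3. \tag{3.2}
$$

Let $h=sv$, $z=h-ih_s$ and $G_1=G_0(h,p\,h_s)$. By (2.1), $h_{ss}+(1-cu)h=s^{-1}G_1+\mathcal S_2$. Equivalently,

$$
z_s=iz-icu\operatorname{Re}z-is^{-1}G_1+\mathcal S_2=iz+\mathcal S_1. \tag{3.3}
$$

Consequently, for every real polynomial $\pi$,

$$
\pi(\partial)v=s^{-1}\operatorname{Re}\big(\pi(ip)z\big)+\mathcal S_2. \tag{3.4}
$$

Finally, put $U_1=u+ub$ and $e^\alpha=b^\alpha-2\partial^\alpha b$. The product rule gives the exact identity

$$
PU_1=\partial_\alpha u\,e^\alpha+bF+u\,\ell(\partial)G. \tag{3.5}
$$

## 4. The high-order estimate

We prove $\mathsf H\lesssim\epsilon+\eta^{3/2}$. Since $|u|_N\lesssim|u|+t|Du|_{N-1}$,

$$
\big\|\tilde w\gamma^{-1}|u|_N\big\|\lesssim\eta. \tag{4.1}
$$

The pointwise bounds give $\|s^2w(|u|+|v|_1)\|\lesssim\eta$. Apply Lemma 4(i) in $L^2$ to $u,v,\partial v,Zv$, between orders $0$ and $N$. Dropping one derivative gains $s^{2\delta}$:

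$$
\big\|ws^{2\delta}(|v|_{N-1}+|Dv|_{N-1})\big\|+\big\|\tilde w\gamma^{-1}s^{2\delta}|u|_{N-1}\big\|\lesssim\eta. \tag{4.2}
$$

Fix $|I|\le N$ and write $\phi=Z^Iv$, $\psi=Z^Iu$ and $m^\alpha=c^\alpha v+B^{\alpha\beta}\partial_\beta v$.

### Step 1. The Klein–Gordon source

We claim that

$$
(P+1-cu)\phi=m^\alpha\partial_\alpha\psi+R_I,\qquad \|wsR_I\|\lesssim\eta^2. \tag{4.3}
$$

Lemma 4(ii), applied to $Zu$ and $v$ at order $N-1$, gives

$$
\big\|ws\big(Z^I(uv)-u\phi\big)\big\|\lesssim\eta\big\|ws^\delta|v|_{N-1}\big\|+\eta\big\|w\gamma^{-20}|u|_N\big\|\lesssim\eta^2.
$$

The same lemma and (3.1) give $\|ws|G_0|_N\|\lesssim\eta^2$.

It remains to expand $Z^I(m^\alpha\partial_\alpha u)$. Since $B$ is a null form, (2.2) bounds each term by

$$
\gamma|DZ^Ju|\big(|Z^Kv|+|DZ^Kv|\big),\qquad |J|+|K|\le N.
$$

There are three cases.

* The terms with $|K|=0$ sum to $m^\alpha\partial_\alpha\psi+O(\eta s^{-1}\gamma^{-19}|Du|_{N-1})$.
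* If $|J|=0$ and $|K|\ge1$, use $\gamma|Du|\lesssim\eta s^{-1}$ and the first part of $\mathsf H$.
* If $|J|,|K|\ge1$, apply Lemma 4(ii) at order $N-2$ to one of $\partial Zu,ZZu$ and one of $Zv,\partial Zv,ZZv$. Since $|u|_2\le\eta s^{-1+\delta}$ and $|v|_2\lesssim\eta\gamma^{-20}$, the contribution to $\|wsR_I\|$ is bounded by
$$
\eta\big\|ws^\delta(|v|_{N-1}+|Dv|_{N-1})\big\|+\eta\big\|ws\gamma^{-19}|Du|_{N-1}\big\|\lesssim\eta^2 .
$$

This proves (4.3). Using the third part of $\mathsf H$ for $m^\alpha\partial_\alpha\psi$, we also obtain

$$
\big\|ws^{1/2}|G|_N\big\|\lesssim\eta^2. \tag{4.4}
$$

### Step 2. The wave at order $N$

By Lemma 4(ii) and $|u|+|\partial u|\lesssim\eta s^{-1/2}$,

$$
\big\|\tilde ws^{1/2}|F|_N\big\|\lesssim\eta\big\|\tilde w(|v|_N+|\partial v|_N)\big\|+\eta\big\|\tilde ws^{-1/2}\gamma^{-20}(|u|_N+|\partial u|_N)\big\|\lesssim\eta^2. \tag{4.5}
$$

Lemma 5 gives

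$$
\|\tilde ws^{-1/2}D\psi\|+\|\tilde ws^{-1/2}D\psi\|_S\lesssim\epsilon+\eta^2. \tag{4.6}
$$

We also need a trace bound for $\psi$ itself. Put $w_*=\tilde w\gamma^{-2}s^{-1/2}$. Integrating $\partial_s(s^2w_*^2\psi^2)$ along rays gives

$$
\|w_*s^{-1/2}\psi\|_S^2\lesssim\epsilon^2+\|w_*\psi\|\,\|w_*\psi_s\|\lesssim\eta^2,
$$

by (4.1), (4.6) and $|\psi_s|\lesssim\gamma^2|D\psi|$. Therefore

$$
\big\|\tilde w\gamma^{-2}s^{-1}(|\psi|+|\partial\psi|)\big\|_S\lesssim\eta. \tag{4.7}
$$

### Step 3. The wave at order $N-1$

Write $\mathbf u=(u,\partial u,\partial^2u)$ and $\mathbf v=(v,\partial v,\partial^2v)$. By (2.2),

$$
\gamma^{-2}|\partial^2f|_{N-1}\lesssim|Pf|_{N-1}+s^{-1}|Df|_N .
$$

Together with (4.2), (4.4) and (4.5), this gives

$$
\big\|w\gamma^{-2}s^{2\delta}|\mathbf v|_{N-1}\big\|+\big\|\tilde w\gamma^{-2}s^{2\delta}|\mathbf u|_{N-1}\big\|\lesssim\eta. \tag{4.8}
$$

By (3.1), $|\mathbf u|\lesssim\eta s^{-1+\delta}$, $|\mathbf v|\lesssim\eta s^{-1}\gamma^{-20}$ and $|\partial u|\le\eta\gamma s^{-2+\delta}$.

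Apply Lemma 4(ii) to (3.5). The quadratic term satisfies

$$
\big\|\tilde ws^2|\partial_\alpha u\,e^\alpha|_{N-1}\big\|\lesssim\eta\big\|\tilde w\gamma s^\delta|\mathbf v|_{N-1}\big\|+\eta\big\|\tilde ws\gamma^{-20}|\partial u|_{N-1}\big\|\lesssim\eta^2 .
$$

The other terms are cubic in $(\mathbf u,\mathbf v)$, with at least one factor $\mathbf v$. Their contribution is bounded by

$$
\eta^2\big\|\tilde ws^{2\delta}\big(|\mathbf v|_{N-1}+\gamma^{-20}|\mathbf u|_{N-1}\big)\big\|\lesssim\eta^3 .
$$

Lemma 5 yields $\|\tilde ws|DU_1|_{N-1}\|\lesssim\epsilon+\eta^2$. Since $\partial(ub)$ is bilinear in $\mathbf u$ and $\mathbf v$, Lemma 4(ii) and (4.8) give $\|\tilde ws|\partial(ub)|_{N-1}\|\lesssim\eta^2$. Hence

$$
\big\|\tilde ws|Du|_{N-1}\big\|\lesssim\epsilon+\eta^2. \tag{4.9}
$$

### Step 4. The Klein–Gordon field at order $N$

By (2.1) and (3.1), $|su_s|\lesssim\eta$. So Lemma 5 applies to $\phi$ with $M=1-cu$. With the corresponding $E$, put $X=\|wE\|+\|wE\|_S$. Then (4.3) gives

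$$
X^2\lesssim\epsilon^2+\eta^2X+|\mathcal I|,\qquad 
\mathcal I=\int_{\Omega_S}sw^2m^\alpha n^\beta\,\partial_\alpha\psi\,\partial_\beta\phi. \tag{4.10}
$$

Estimating $\mathcal I$ by absolute values would lose $s^{1/2}$. We use instead the oscillation of $m^\alpha$.

By (3.3) and (3.4), $m^\alpha_{ss}=-m^\alpha+\mathcal S_2$. Set $Y^\alpha=sw^2m^\alpha_s$. Then (2.1) gives

$$
\partial^\beta Y^\alpha=sw^2(n^\beta m^\alpha+\mathcal S_2).
$$

This identity, its derivative, and (3.1) give $|Y|+|\partial Y|+|\partial^2Y|\lesssim\eta w^2\gamma^{-19}$. Replacing $sw^2m^\alpha n^\beta$ by $\partial^\beta Y^\alpha$ changes $\mathcal I$ by at most

$$
C\eta\int w^2\gamma^{-19}s^{-1/2}|\partial\psi||\partial\phi|\lesssim\eta^3.
$$

Let $T_{\alpha\beta}=\partial_\alpha\psi\,\partial_\beta\phi+\partial_\beta\psi\,\partial_\alpha\phi-\mathsf g_{\alpha\beta}\,\partial^\nu\psi\,\partial_\nu\phi$. We have the identities

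$$
2\partial_\alpha\psi\,\partial_\beta\phi=T_{\alpha\beta}+\partial_\alpha(\psi\,\partial_\beta\phi)-\partial_\beta(\psi\,\partial_\alpha\phi)+\mathsf g_{\alpha\beta}\big(\partial^\nu(\psi\,\partial_\nu\phi)+\psi P\phi\big),
$$

$$
-\partial^\beta T_{\alpha\beta}=P\psi\,\partial_\alpha\phi+(P+1)\phi\,\partial_\alpha\psi-\partial_\alpha(\phi\psi)+\psi\,\partial_\alpha\phi .
$$

Multiply the first by $\partial^\beta Y^\alpha$ and integrate by parts, using the second for the term containing $T$. The bulk terms are bounded by

$$
C\eta\int w^2\gamma^{-19}\Big[(|\psi|+|P\psi|)(|\phi|+|\partial\phi|)+(|\psi|+|\partial\psi|)\,|(P+1)\phi|\Big].
$$

This is $O(\eta^3)$ by (4.1) and (4.4)–(4.6). The boundary term at $t=2$ is $O(\eta\epsilon^2)$. The boundary term at $s=S$ is bounded by

$$
C\eta\int_{s=S}w^2\gamma^{-18}(|\psi|+|\partial\psi|)(|\phi|+|\partial\phi|)\,S^2dA\lesssim\eta^2X,
$$

by (4.7).

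Thus (4.10) gives $X\lesssim\epsilon+\eta^{3/2}$. Together with (4.6) and (4.9), this proves the first bound of Proposition 7.

## 5. The pointwise estimate

We now prove $\mathsf L\lesssim\zeta$.

### The Klein–Gordon amplitude

The equation for $h$ and $u_s\in\mathcal O_2$ give

$$
\partial_s(|z|^2-cuh^2)=2s^{-1}h_sG_1+\mathcal S_2'.
$$

The real cubic form $2h_sG_1$ equals $\operatorname{Re}(d_3z^3+d_1z|z|^2)$ for some polynomials $d_1,d_3$ in $n$. Define

$$
\rho=|z|^2-cuh^2-\frac1s\operatorname{Re}\Big(\frac{d_3z^3}{3i}+\frac{d_1z|z|^2}{i}\Big).
$$

By (3.3), $\rho=|z|^2+\mathcal S_1'$ and $\rho_s\in\mathcal S_2'$. We claim that, for any fixed $k$,

$$
|\rho|_k\lesssim\zeta^2\gamma^{-k}, \tag{5.1}
$$

with no loss in $s$.

A word in Lorentz fields commutes with $\partial_s$. For such a word, integrate along the ray from the point where it enters $\mathcal K$. There the function either vanishes or, on $t=2$, is $O(\zeta^2)$. Any other word is a linear combination of operators $Z^J\partial$, and $\partial\rho\in\mathcal S_1'$ by (2.1). This proves (5.1).

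In particular $|z|\lesssim\zeta\gamma^{-22}$. By (3.4), the second estimate in (3.1) holds with constant $C\zeta$.

### The effective wave equation

**Lemma 9.** There is $U=u+ub+\mathcal S_3'$ such that

$$
PU=s^{-2}\omega\rho\,U+\mathcal S_4'. \tag{5.2}
$$

*Proof.* Put $U_2=U_1+\partial_\alpha u\,e^\alpha$. Since $(P+1)e^\alpha\in\mathcal S_2$, (3.5) gives

$$
PU_2=e^\alpha\partial_\alpha F-2\partial_\alpha\partial_\beta u\,\partial^\beta e^\alpha+bF+u\,\ell(\partial)G+\mathcal S_4'.
$$

Apply the first formula of (2.1) to $\partial u\in\mathcal O_2$, in each index in turn. This gives $\partial_\alpha\partial_\beta u=p_\alpha p_\beta u_{ss}+\mathcal O_3$. Taking the trace gives $u_{ss}=ub+\mathcal O_3$.

Put $e=p_\alpha e^\alpha=p_\alpha b^\alpha+2b_s$. Using (3.2), we obtain

$$
PU_2=u\big[e\,b_s+2b\,e_s+b^2+\ell(\partial)G_0\big]+cu^2b+\mathcal S_4'.
$$

By (3.3) and (3.4), the bracket is $s^{-2}$ times a real quadratic form in $z$, modulo $\mathcal S_3$.

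Let $\langle\cdot\rangle$ denote the average of such a form over the argument of $z$. At leading order, $\langle be_s\rangle=-\langle eb_s\rangle$ and $\langle b_s^2\rangle=\langle b^2\rangle$. So the average of the bracket is

$$
-\langle b^2\rangle-\langle p_\alpha b^\alpha b_s\rangle+\ell(0)\langle G_0\rangle=s^{-2}\omega|z|^2,
$$

with $\omega$ as in (1.2). Thus, for some polynomial $\omega_2(n)$,

$$
PU_2=s^{-2}\omega|z|^2u+\operatorname{Re}(f_1+f_2)+\mathcal S_4',\qquad f_1=cs^{-1}\ell(ip)u^2z,\quad f_2=s^{-2}\omega_2uz^2 .
$$

We have $f_j\in\mathcal S_3'$ and $\partial_sf_j=ijf_j+\mathcal S_4'$. Hence $Pf_j=-j^2f_j+\mathcal S_4'$. Take $U=U_2+\operatorname{Re}(f_1+f_2/4)$. Replacing $|z|^2u$ by $\rho U$ in the equation adds only an $\mathcal S_4'$ error. ∎

Fix a smooth $\chi(t)$ that vanishes near $t=2$ and equals 1 for $t\ge3$. On $t\le3$, all the required bounds follow from Lemma 8. By (3.1) and Lemma 9, $|U|_2\lesssim\eta s^{-1}q^\delta$. Then (5.1) and (5.2) give

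$$
|P(\chi U)|_2\lesssim\zeta s^{-1}t^{-2}q^\delta .
$$

Lemma 6, applied to $Z^J(\chi U)$ for $|J|\le2$, gives $|\chi U|_2\lesssim\zeta s^{-1}q^\delta$. The same bound follows for $|u|_2$.

For $\varphi=s\chi U$ we have $\varphi_{ss}=sP(\chi U)+s^{-2}\Delta_{\mathbb H}\varphi$. Thus $|\varphi|+s^2|\varphi_{ss}|\lesssim\zeta q^\delta$. Taylor's formula on the segment $[s/2,s]$ of a ray gives $|\varphi_s|\lesssim\zeta s^{-1}q^\delta$. By (2.1),

$$
|\partial(\chi U)|\lesssim\zeta\gamma s^{-2}q^\delta=\zeta s^{-1}q^{\delta-1}.
$$

Finally, $\partial(U-u)=u\,\partial b+\mathcal S_3'=O(\zeta s^{-2}q^\delta)$. This proves $\mathsf L\lesssim\zeta$, and completes the proofs of Proposition 7 and Theorem 1(a). ∎

## 6. Proof of Theorem 2

Now $\zeta\approx\epsilon$ and all estimates are global. Since $\rho_s\in\mathcal S_2'$, the function $\rho$ converges along each ray to some $\rho_\infty(n)\ge0$, with

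$$
\rho_\infty\lesssim\epsilon^2\gamma^{-20},\qquad |\rho-\rho_\infty|\lesssim\epsilon^2s^{-3/4}\gamma^{-20}.
$$

### The wave

Put $\mathcal V=\gamma^2\omega\rho_\infty=O(\epsilon^2)$, regarded as a function of $y\in\mathbb B$. By (5.2) and Lemma 6, $\varphi=s\chi U$ satisfies

$$
\varphi=K*(\mathcal V\varphi+f),\qquad f=st^2[P,\chi]u^0+O(\epsilon^2e^{-\tau/2}). \tag{6.1}
$$

Here $u^0$ is the free wave with data $(u_0,u_1)$. In particular $f=O(\epsilon e^{-\tau/2})$.

Write $J_\sigma=K_\sigma-\Pi$. The equations

$$
\mu=\Pi(\mathcal V\Psi),\qquad \Psi=1+\int_0^\infty e^{-\mu\sigma}J_\sigma(\mathcal V\Psi)\,d\sigma
$$

define a contraction on $\{|\mu|\le\frac18,\ \|\Psi\|_\infty\le2\}$. The fixed point has $\Psi=1+O(\epsilon^2)$ and $\mu=\Pi\mathcal V+O(\epsilon^4)$. Since $dA=\gamma^3dy$, this is the stated formula for $\mu$. Direct integration gives

$$
K*(e^{\mu\tau}\mathcal V\Psi)=e^{\mu\tau}\Psi-1-j,\qquad 
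j(\tau)=\int_\tau^\infty e^{\mu(\tau-\sigma)}J_\sigma(\mathcal V\Psi)\,d\sigma=O(\epsilon^2e^{-\tau/2}).
$$

For an unknown $R$, put $g_1=\mathcal VR+f$ and $a_\infty=\int_0^\infty\Pi g_1\,d\tau$. The equation

$$
R=-a_\infty j-\int_\tau^\infty\Pi g_1\,d\tau'+J*g_1
$$

defines a contraction in the norm $\sup_{\tau\ge0} e^{\tau/4}\|R(\tau)\|_\infty$, and its solution has norm $O(\epsilon)$. Substitution shows that $a_\infty e^{\mu\tau}\Psi+R$ solves (6.1). By Gronwall's inequality it equals $\varphi$. This proves the expansion of $u$.

Apply Lemma 6 to $\chi u^0$ and let $\tau\to\infty$ at $y=0$. With Poisson's formula, this gives

$$
a_\infty=\lim_{t\to\infty}t\,u^0(t,0)+O(\epsilon^2)=\frac1{2\pi}\int u_1\,dx+O(\epsilon^2).
$$

### The Klein–Gordon field

Along each ray put $\Theta=s-\frac c2\int^su\,ds'$. By (3.3),

$$
\partial_s(e^{-i\Theta}z)=e^{-i\Theta}\big(-\tfrac{ic}2u\bar z-is^{-1}G_1\big)+O(\epsilon s^{-3/2}\gamma^{-2}).
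$$

The expression in parentheses is a sum of terms $g_j\in\mathcal S_1$ with $\partial_sg_j=ijg_j+\mathcal S_2$ and $j\in\{-2,-1,0,2\}$. Up to the same error, each $e^{-i\Theta}g_j$ is the $s$-derivative of $e^{-i\Theta}g_j/(i(j-1))$. Therefore

$$
e^{-i\Theta}z=z_\infty(n)+O(\epsilon s^{-1/2}\gamma^{-2}),\qquad |z_\infty|^2=\rho_\infty .
$$

Along a ray $ds/s=dq/q$. So the expansion of $u$ gives

$$
\int^su\,ds'=a_\infty\Psi\,\frac{q^\mu-1}\mu+C(n)+O(\epsilon q^{-1/4}).
$$

Since $v=s^{-1}\operatorname{Re}z$, the expansion of $v$ follows.

For (1.3), use the energy identity with multiplier $\partial_t$:

$$
\int_{s=S}\Big(\gamma^{-2}v_t^2+t^{-2}\sum_a|L_av|^2+v^2\Big)S^2\gamma\,dA=\int(v_1^2+|\nabla v_0|^2+v_0^2)\,dx+2\int_{\Omega_S}v_tG .
$$

By (3.4), the left side is $\int\gamma\rho_\infty\,dA+O(\epsilon^2S^{-1/2})$. By (3.1), the last integral is $O(\epsilon^3S^\delta)$. Choose $S=1/\epsilon$. ∎

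## 7. Proof of Theorem 1(b)

Notation introduced in Sections 7 and 8 is local to each section. Constants may depend on the fixed background wave, but not on $T$.

### The background

If $\bar u$ is a free wave, then $(\bar u,0)$ solves (1.1). Take radial data $(0,\bar u_1)$, and put $\sigma=t-r$ and $\xi=(1,-x/r)$.

We use two classical consequences of Poisson's formula [H, §6.2]. First, $|\partial^j\bar u|\lesssim_j(t\sigma)^{-1/2}$ on $\mathcal K$. Second, as $t\to\infty$, uniformly for bounded $\sigma$,

$$
\sqrt t\,\bar u\to\mathcal F(\sigma),\qquad \sqrt t\,\partial_\alpha\bar u\to\xi_\alpha\mathcal F'(\sigma),\qquad 
\mathcal F(\sigma)=\frac1{2\sqrt2\,\pi}\int(\sigma-2+x_1)_+^{-1/2}\bar u_1(x)\,dx .
$$

Choose $\bar u_1=\pm\varepsilon\beta(x/h)$, where $\beta\ge0$ is a nonzero radial bump function. Then $\mathcal F=\pm\varepsilon h^{3/2}\mathcal F_1((\sigma-2)/h)$, where $\mathcal F_1\ge0$ and $\mathcal F_1'$ takes both signs. For $|\sigma-2|\ge\frac12$, both $\mathcal F$ and $\mathcal F'$ are $O(\varepsilon h^2)$.

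Since (N) fails, a suitable sign and small $h$ give

$$
\Lambda:=\max_{\sigma,\xi}\big[A^\beta\xi_\beta\,\mathcal F(\sigma)+B^{\alpha\beta}\xi_\alpha\xi_\beta\,\mathcal F'(\sigma)\big]\gtrsim\varepsilon h^{3/2}.
$$

For small $h$ the maximum is therefore attained at some $\sigma_0$ with $|\sigma_0-2|<\frac12$. After a rotation, it is attained in the direction $x/r=e_1$. Fix $h$, and then fix $\varepsilon$ so that $\|\bar u_1\|_{H^k}\le\epsilon/2$.

Put $a^\beta=A^\beta\bar u+B^{\alpha\beta}\partial_\alpha\bar u$ and $a=c\bar u+c^\alpha\partial_\alpha\bar u$. Define the nondecreasing function

$$
\Gamma(t)=\frac12\int_2^t\sup_x\,(a^\beta\xi_\beta)\,dt'=(\Lambda+o(1))\sqrt t .
$$

### A sharp upper bound for the linearized flow

The linearized Klein–Gordon equation is $(P+1)v=a^\beta\partial_\beta v+av$. Put $e=\frac12(|\partial v|^2+v^2)$ and $\mathcal G^2=|\nabla v+(x/r)v_t|^2+v^2$. For solutions supported in $\mathcal K$,

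$$
\frac d{dt}\int\frac e\sigma\,dx+\int\frac{\mathcal G^2}{2\sigma^2}\,dx=\int\frac{v_t(P+1)v}\sigma\,dx .
$$

We have $\partial_\beta v=\xi_\beta v_t+O(\mathcal G)$ and $v_t^2=e+O(\mathcal G\sqrt e)$. Therefore

$$
v_t(P+1)v\le2\Gamma'e+C(t\sigma)^{-1/2}\mathcal G\sqrt e\le\Big(2\Gamma'+\frac Ct\Big)e+\frac{\mathcal G^2}{2\sigma}.
$$

Since $1\le\sigma\le t$, between times $t'\le t\le T$ the energy norm grows by a factor of at most

$$
T^Ce^{\Gamma(t)-\Gamma(t')}. \tag{7.1}
$$

For $\lambda\ge1$ define

$$
\|f\|_X=\sum_{i,j\in\{0,1\}}\lambda^{-i}\|\partial_1^i\partial_2^jf\|_{L^2}.
$$

One-dimensional Sobolev embedding in each variable, after rescaling $x_1$, gives

$$
\|f\|_\infty\lesssim\lambda^{1/2}\|f\|_X,\qquad \|fg\|_X\lesssim\lambda^{1/2}\|f\|_X\|g\|_X. \tag{7.2}
$$

Commuting with $\lambda^{-1}\partial_1$ and $\partial_2$ produces lower-order terms with bounded coefficients. By Duhamel's formula, (7.1) also holds in $X$, with a larger $C$ independent of $\lambda$.

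The linearized equation for $\tilde u=u-\bar u$ has a source linear in $(v,\partial v)$, whose coefficients and their derivatives are bounded. So (7.1) holds for the full linearized flow of $\mathbf U=(\tilde u,\partial\tilde u,v,\partial v)$ in $X$.

### A wave packet attaining this rate

Let $\mathsf a$ solve $2(\partial_t+\partial_1)\mathsf a=(a^0-a^1)\mathsf a$. Take $\mathsf a(2,\cdot)$ supported in the unit disc and equal to 1 on $|x|\le\frac34$.

On the support of $\mathsf a$ we have $x/r=e_1+O(1/t)$, so $a^0-a^1\le2\Gamma'+O(t^{-3/2})$. Solving the transport equation gives $|\partial^j\mathsf a|\lesssim t^je^{\Gamma(t)}$.

On the ray $x=(t-\sigma_0,0)$ we have $\mathsf a(T)=e^{\Gamma(T)-o(\sqrt T)}$. The gradient of the exponent is $O(T)$, so the same estimate holds on a disc of radius $1/T$.

Set

$$
\lambda=e^{\Lambda\sqrt T/(2k)},\qquad v^{\rm app}=\lambda^{-1}\mathsf a\sin\big(\lambda(t-x_1)\big),\qquad \theta=\lambda^{-3/4}e^{-\Gamma(T)}.
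$$

The function $v^{\rm app}$ solves the linearized equation up to an error of $X$ norm at most $\lambda^{-1}T^Ce^{\Gamma(t)}$. Also

$$
\|\lambda^{-1}\partial_1\partial_tv^{\rm app}(T)\|_{L^2}\ge e^{\Gamma(T)-o(\sqrt T)}.
$$

### The nonlinear solution

Solve (1.1) with the data of $(\bar u,\theta v^{\rm app})$. Their $H^k$ norm is at most $\epsilon/2+C\theta\lambda^k\le\epsilon$ for large $T$. By (7.1) and (7.2),

$$
\|\mathbf U(t)\|_X\le T^C\theta e^{\Gamma(t)}+T^C\lambda^{1/2}\int_2^te^{\Gamma(t)-\Gamma(t')}\|\mathbf U(t')\|_X^2\,dt'.
$$

Here $\lambda^{1/2}\theta e^{\Gamma(T)}=\lambda^{-1/4}$ decays faster than any power of $T$. A continuity argument gives $\|\mathbf U(t)\|_X\le2T^C\theta e^{\Gamma(t)}$. By (7.2), $\mathbf U$ stays bounded, so the solution exists up to time $T$.

The difference $v-\theta v^{\rm app}$ solves the linearized equation with zero data and a source of $X$ norm at most $T^C\lambda^{-1/4}\theta e^{\Gamma(t)}$. Applying (7.1) once more,

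$$
\mathcal E(T)\gtrsim\lambda\theta e^{\Gamma(T)}\big(e^{-o(\sqrt T)}-T^C\lambda^{-1/4}\big)=\lambda^{1/4}e^{-o(\sqrt T)}.
$$

This proves Theorem 1(b) with $\nu=\Lambda/(10k)$. ∎

## 8. Proof of Theorem 3

### The data

Let $\bar u$ be the free wave with data $(0,\varepsilon\beta_1)$ at $t=\frac32$. Here $\beta_1\ge0$ is smooth, radial, supported in $r\le\frac12$, and equal to 1 on $r\le\frac14$. Fix $\varepsilon>0$ as small as desired. Poisson's formula gives $\bar u\gtrsim t^{-1/2}$ on the cone $r=t-\frac32\ge\frac14$.

Let $T$ be large and $d=T^{-3}$. Choose a nonzero $\beta_2\in C_c^\infty(0,1)$ with $\beta_2\ge0$. At $t=2$ prescribe

$$
v_0=0,\qquad v_1=e^{-T^{1/4}}\beta_2\Big(\frac{1/2-r}{d}\Big),\qquad u_0=\bar u,\qquad u_1=\bar u_t+v_1 .
$$

As $T\to\infty$, $v_1\to0$ in every $H^k$. Suppose, for a contradiction, that the smooth solution exists on $[2,T]$. It is radial by uniqueness.

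### Reduction to a thin strip

Use the coordinates $\sigma=t-r-\frac32$ and $\tau=t+r-\frac52$ on the rectangle $0\le\sigma\le d$, $-d\le\tau\le T$. There $\frac14\le r\le T$. Put

$$
V=r^{1/2}v,\qquad Y=r^{1/2}(u-v-\bar u),
$$

extended by zero to $t<2$. Both vanish on $\sigma=0$ and on $t=2$, and $Y$ has zero Cauchy data. For $t>2$,

$$
4Y_{\tau\sigma}=\frac Y{4r^2}+V,\qquad 
4V_{\tau\sigma}=\partial_t\mathcal N+\Big(\frac1{4r^2}-1-\bar u_t-r^{-1/2}Y_t\Big)V, \tag{8.1}
$$

where

$$
\mathcal N=\bar uV+\tfrac14r^{-1/2}\big(V^2+(V+2Y)^2\big)-r^{-1/2}Y^2 .
$$

Define

$$
H(\tau)=\int_0^dV\,d\sigma,\qquad M(\tau)=\int_0^d|V|\,d\sigma,
$$

$$
\mathcal M(\tau)=\int_{-d}^\tau M\,d\tau',\qquad \Phi(\tau)=\int_{-d}^\tau\!\int_0^d\frac{V^2}{r^{1/2}}\,d\sigma\,d\tau' .
$$

Integrate the first equation of (8.1), using $\iint r^{-2}\lesssim d$ and $\partial_t=\partial_\tau+\partial_\sigma$. On the rectangle truncated at $\tau$, this gives $|Y|\lesssim\mathcal M(\tau)$ and $\|Y_t\|_{L^2}\lesssim T\|V\|_{L^2}$. By Cauchy–Schwarz,

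$$
\sup Y^2\lesssim dT^{3/2}\Phi(\tau),\qquad \iint|Y_tV|\lesssim T^{3/2}\Phi(\tau). \tag{8.2}
$$

Put $\alpha(\tau)=\frac14\bar u|_{\sigma=0}$, so that $T^{-1/2}\lesssim\alpha\lesssim1$, and let $\mathcal Af(\tau)=\int_{-d}^\tau\alpha f$.

Apply d'Alembert's formula to the second equation of (8.1). The term $\partial_t\mathcal N$ contributes

$$
\frac14\int_{-d}^\tau\mathcal N(\tau',\sigma)\,d\tau'+\frac14\int_0^\sigma\mathcal N(\tau,\sigma')\,d\sigma'.
$$

Hence

$$
V=\mathcal AV+V^++V^{\rm err}. \tag{8.3}
$$

Here $V^+\ge0$ consists of the free one-dimensional solution and the contributions of the two positive squares in $\mathcal N$. Put $Q=\int_0^dV^+d\sigma$ and $\mathcal D=\int_0^d|V^{\rm err}|\,d\sigma$. Then

$$
Q\ge H_0\mathbf 1_{\tau\ge0}+\tfrac1{16}\Phi,\qquad H_0\approx d^2e^{-T^{1/4}} .
$$

Since $\bar u=4\alpha+O(d)$, the terms of $V^{\rm err}$ not involving $Y$ are $O(M+\mathcal M)$. By (8.2), those involving $Y$ are $O(T^{3/2}\Phi)$. Also $\mathcal M\lesssim T^{1/2}\mathcal AM$. Integrating in $\sigma$ gives

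$$
\mathcal D\lesssim dT^{3/2}(M+\mathcal AM+Q). \tag{8.4}
$$

### Absorbing the error

The resolvent $\mathcal R=(1-\mathcal A)^{-1}$ is

$$
\mathcal Rf(\tau)=f(\tau)+\int_{-d}^\tau\alpha(\tau')\exp\Big(\int_{\tau'}^\tau\alpha\Big)f(\tau')\,d\tau'.
$$

For $f\ge0$, this formula gives $f\le\mathcal Rf$, $\mathcal R\mathcal Af\le\mathcal Rf$ and $\mathcal R^2f\lesssim T\,\mathcal Rf$.

By (8.3), $M\le\mathcal R(Q+\mathcal D)$. Applying $\mathcal R$ to (8.4) therefore gives

$$
\mathcal R\mathcal D\lesssim dT^{5/2}\,\mathcal R(Q+\mathcal D).
$$

Since $dT^{5/2}=T^{-1/2}$, we get $\mathcal R\mathcal D\le\frac12\mathcal RQ$ for large $T$. Using (8.3) again, for $\tau\ge0$,

$$
H\ge\mathcal RQ-\mathcal R\mathcal D\ge\tfrac12H_0\exp\Big(\int_0^\tau\alpha\Big)+\tfrac1{32}\Phi .
$$

For $\tau\ge T/2$ the exponent is at least a constant times $\sqrt T$, so the first term exceeds 1. By Cauchy–Schwarz, $\Phi\ge T^{-1/2}d^{-1}\int_0^\tau H^2$. Thus, for large $T$,

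$$
H(\tau)\ge1+\int_{T/2}^\tau H^2\,d\tau'\qquad(T/2\le\tau\le T).
$$

No continuous function satisfies this inequality on an interval of length greater than 1. This contradiction proves Theorem 3. ∎

## References

[A] S. Alinhac, The null condition for quasilinear wave equations in two space dimensions I, *Invent. Math.* 145 (2001).

[C] D. Christodoulou, Global solutions of nonlinear hyperbolic equations for small initial data, *Comm. Pure Appl. Math.* 39 (1986).

[Ch] X. Cheng, Global well-posedness of a two dimensional wave-Klein-Gordon system with small non-compactly supported data, arXiv:2312.00821.

[D1] S. Dong, Stability of a wave and Klein-Gordon system with mixed coupling, arXiv:1912.05578.

[D2] S. Dong, Global solution to the wave and Klein-Gordon system under null condition in dimension two, arXiv:2005.04767.

[DM] S. Duan and Y. Ma, Global solutions of wave-Klein-Gordon system in two spatial dimensions with strong couplings in divergence form, arXiv:2010.08951.

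[DMY] S. Dong, Y. Ma and X. Yuan, Asymptotic behavior of 2D wave-Klein-Gordon coupled system under null condition, arXiv:2202.08139.

[DW1] S. Dong and Z. Wyatt, Stability of a coupled wave-Klein-Gordon system with quadratic nonlinearities, *J. Differential Equations* 269 (2020).

[DW2] S. Dong and Z. Wyatt, Two dimensional wave–Klein-Gordon equations with semilinear nonlinearities, arXiv:2011.11990.

[Gr] E. Grenier, On the nonlinear instability of Euler and Prandtl equations, *Comm. Pure Appl. Math.* 53 (2000).

[H] L. Hörmander, *Lectures on Nonlinear Hyperbolic Differential Equations*, Springer, 1997.

[IS] M. Ifrim and A. Stingo, Almost global well-posedness for quasilinear strongly coupled wave-Klein-Gordon systems in two space dimensions, arXiv:1910.12673.

[J] F. John, Blow-up for quasilinear wave equations in three space dimensions, *Comm. Pure Appl. Math.* 34 (1981).

[K] S. Klainerman, Global existence of small amplitude solutions to nonlinear Klein-Gordon equations in four space-time dimensions, *Comm. Pure Appl. Math.* 38 (1985).

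[LM] P. G. LeFloch and Y. Ma, *The Hyperboloidal Foliation Method*, World Scientific, 2014.

[M] Y. Ma, Global solutions of nonlinear wave-Klein-Gordon system in two spatial dimensions: weak coupling case, arXiv:1907.03516.

[Sh] J. Shatah, Normal forms and quadratic nonlinear Klein-Gordon equations, *Comm. Pure Appl. Math.* 38 (1985).

[St] A. Stingo, Global existence of small amplitude solutions for a model quadratic quasi-linear coupled wave-Klein-Gordon system in two space dimension, with mildly decaying Cauchy data, arXiv:1810.10235.
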